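\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}

\title[Jumping numbers and $F$-jumping numbers]{Jumping numbers and $F$-jumping numbers in a two-dimensional regular local ring}
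\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the jumping numbers of an ideal in two variables over a field of characteristic zero are exactly the numbers which are $F$-jumping numbers of its reductions at a dense set of primes. To do this, we attach a space of differentials on a curve to each vertex of the dual graph. We then show by a transcendence argument that the Cartier operator on this space has nonzero trace at a positive proportion of primes.
\end{abstract}

\maketitle

\section{Introduction}

The multiplier ideals $\cJ(\fa^t)$ of an ideal $\fa$ in characteristic zero form a decreasing family, and the values of $t$ at which it drops are the jumping numbers of $\fa$. In characteristic $p$ the same role is played by the test ideals $\tau(\fa^t)$ and the $F$-jumping numbers. Hara and Yoshida showed in~\cite{HY} that, for fixed $t$, the multiplier ideal reduces to the test ideal for all large $p$. This does not imply that a jumping number $\xi$ is ever an $F$-jumping number, because that involves all $t<\xi$ at a single prime. Musta\c{t}\u{a}, Takagi and Watanabe conjectured in~\cite{MTW} that it does happen infinitely often for the smallest jumping number. Musta\c{t}\u{a} and Srinivas conjectured in~\cite{MS} that at a dense set of primes the two families agree for all $t$. The aim of this article is to prove, in dimension two, what their conjecture predicts for each individual jumping number.

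In characteristic zero the two-dimensional theory is explicit. The contribution of an exceptional divisor was analysed by Smith and Thompson in~\cite{ST} and by Tucker in~\cite{T}. J\"arvilehto computed the jumping numbers of a simple complete ideal in~\cite{J}, and Hyry and J\"arvilehto gave a formula for every complete ideal in~\cite{HJ}. Much less is known after reduction modulo $p$. The two families agree for monomial ideals~\cite{HY}, and the conjecture on the smallest jumping number holds for polynomials with very general coefficients~\cite{He}. The general conjecture, taken in all dimensions, is equivalent to the weak ordinarity conjecture (see \cite{MS} and~\cite{M}). Already for a union of lines in the plane it would give infinitely many ordinary primes for every hyperelliptic curve over a number field, which is an open problem.

To state the results, let $k$ be a field of characteristic zero and let $\fa$ be any nonzero proper ideal of $R=k[x,y]_{(x,y)}$. Choose a finitely generated subring $S\subset k$ over which $\fa$ is defined, and write $\fa_s$ for its reduction at a closed point $s\in\Spec S$. Our main result, Theorem~\ref{main}, says that
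$$
\{\text{jumping numbers of }\fa\}=
\left\{\xi\;\middle|\;
\begin{array}{l}
\xi\text{ is an $F$-jumping number of }\fa_s\\
\text{for a Zariski dense set of }s
\end{array}\right\}.
$$
Over a number field, each jumping number occurs at a set of primes of positive lower logarithmic density. For a complete ideal, the formula of~\cite{HJ} therefore lists exactly the numbers that recur as $F$-jumping numbers. The primes we obtain depend on $\xi$, and we do not prove the full conjecture of~\cite{MS}. We do show in Theorem~\ref{half} that, for a plane curve, at least half of the jumping numbers occur simultaneously at a positive proportion of primes.

The proof has two parts. Taking residues along a vertex of the dual graph, in the spirit of~\cite{MS}, we reduce the problem to showing that the Cartier operator is not nilpotent on a given eigenspace of differentials of a cyclic cover of the line. We then show that its trace on this eigenspace is often nonzero. The trace is a linear expression $\lambda(v^{[p]})$ in the $p$th power of an invariant vector field on an abelian variety, and Theorem~\ref{power} states that such an expression cannot vanish at almost all primes unless $\lambda(v)=0$.

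The closest published results on such $p$th powers are the algebraicity theorems of D.~and G.~Chudnovsky~\cite{CC}, Andr\'e~\cite{A} and Bost~\cite{B}. They concern subspaces which are closed under $p$th powers, and the kernel of our $\lambda$ need not be one. We combine their use of divisibility and of growth of order two with the method of Baker and W\"ustholz for hyperplanes (see~\cite{W}). The zero estimate is of the type introduced by Masser, W\"ustholz and Philippon (see~\cite{P}), and we prove the version that we need. Theorem~\ref{half} rests on a norm argument of the kind used by Ogus in~\cite{O}. We end with some examples.

\section{Preliminaries}

We recall here the facts that will be used. General references are \cite{L} for multiplier ideals, \cite{BMS} for test ideals and \cite[Section 7]{K} for the Cartier operator. We identify ideals of $R$ with submodules of $\omega_R=R\,dx\wedge dy$.

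\subsubsection*{Jumping numbers}

Let $X\to\Spec R$ be a log resolution of $\fa$ obtained by blowing up points. Write $\fa\cO_X=\cO_X(-D)$ with $D=\sum_\mu d_\mu E_\mu$. The $E_\mu$ are the exceptional curves, which are the vertices of the dual graph, together with the strict transforms of the curves on which $\fa$ vanishes. Extending $k$ does not change the jumping numbers, so we may assume that every exceptional curve is a projective line over $k$. If $\ord_\mu$ denotes the order of a $2$-form along $E_\mu$, then
$$
\cJ(\fa^t)=\{\eta\in\omega_R\mid \ord_\mu\eta\ge\lfloor td_\mu\rfloor\text{ for all }\mu\}.
$$
For $\xi>0$ and small $\epsilon>0$, the ideal $\cJ(\fa^{\xi-}):=\cJ(\fa^{\xi-\epsilon})$ is given by the conditions $\ord_\mu\eta\ge\lceil\xi d_\mu\rceil-1$. Thus $\xi$ is a \textit{jumping number} if and only if there are $\eta$ and $\mu$ with
\begin{equation}\label{witness}
\eta\in\cJ(\fa^{\xi-}),\qquad \xi d_\mu\in\bbZ,\qquad \ord_\mu\eta=\xi d_\mu-1.
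\end{equation}
We will need the local vanishing theorem \cite[Theorem 9.4.1]{L}:
\begin{equation}\label{vanishing}
H^1(X,\omega_X(-\lfloor tD\rfloor))=0.
\end{equation}

\subsubsection*{The Cartier operator}

On a smooth variety over a finite field of characteristic $p$, let $\cC$ be the Cartier operator on rational forms of top degree. It is additive, satisfies $\cC(h^p\eta)=h\,\cC(\eta)$, and commutes with generically \'etale pullback. Along a prime divisor $E$ we have $\ord_E\cC\eta\ge\lfloor(\ord_E\eta)/p\rfloor$. If $\eta$ has at most a simple pole along $E$, then
\begin{equation}\label{rescar}
\Res_E\cC\eta=\cC\Res_E\eta.
\end{equation}
On a curve, this means that $\cC$ replaces the residue at a simple pole by its $p$th root.

On an abelian variety $A$, we regard $v\in\Lie A$ as an invariant derivation. Its $p$th power is again an invariant derivation, denoted by $v^{[p]}$. A linear form $\lambda$ on $\Lie A$ is an invariant $1$-form, and
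\begin{equation}\label{dual}
\lambda(v^{[p]})=\big((\cC\lambda)(v)\big)^p.
\end{equation}
For the Jacobian of a curve, the operator $\cC$ on invariant forms is the Cartier operator on the holomorphic forms of the curve.

\subsubsection*{Test ideals}

Now let the ground field be finite. The \textit{test ideal} is
$$
\tau(\fa^t)=\bigcup_{e\ge1}\cC^e\big(\fa^{\lceil tp^e\rceil}\omega_R\big).
$$
It commutes with localization and with finite extensions of the ground field. We call $\xi>0$ an \textit{$F$-jumping number} if $\tau(\fa^t)\ne\tau(\fa^\xi)$ for every $t<\xi$. The bound on $\ord_E\cC\eta$ gives
\begin{equation}\label{tauJ}
\ord_\mu\eta\ge\lfloor td_\mu\rfloor\qquad\text{for all }\eta\in\tau(\fa^t).
\end{equation}

\subsubsection*{Reduction modulo primes}

A \textit{model} of an ideal $\fa$ in characteristic zero consists of a finitely generated subring $S\subset k$ and generators of $\fa$ in $S[x,y]$. For a closed point $s\in\Spec S$, these generate an ideal $\fa_s$ of $R_s=k(s)[x,y]_{(x,y)}$. By \cite[Theorem 6.8]{HY}, for each rational $t$ the ideal $\tau(\fa_s^t)$ is the reduction of $\cJ(\fa^t)$ for all $s$ in a dense open set depending on $t$.

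If $\fp$ is a prime of a number field $K$, then $p$ always denotes its residue characteristic. We say that $\fp$ has \textit{degree one} if $\Nm\fp=p$. The words \textit{almost all} mean all but finitely many. The \textit{lower logarithmic density} of a set $\cP$ of primes is
$$
\liminf_{Y\to\infty}\frac1{\log Y}\sum_{\fp\in\cP,\ \Nm\fp\le Y}\frac{\log \Nm\fp}{\Nm\fp}.
$$

\section{Residues along a vertex}\label{residues}

In this section $k=K$ is a number field, which we allow ourselves to enlarge. Fix a rational number $\xi>0$.

Take an integer $r>\xi$, and let $f\in\fa^r$ be a product of $r$ general linear combinations of generators of $\fa$. By Bertini's theorem, the divisor of $f$ on $X$ is $F=rD+H$, where $H$ is reduced and has no component in common with $D$, and $F$ has simple normal crossings. Set $c=\xi/r<1$, so that $\lfloor cF\rfloor=\lfloor\xi D\rfloor$. Let $n$ be the denominator of $c$. We assume that $K$ contains the $n$th roots of unity. Then $p\equiv1\pmod n$ for almost all primes of degree one.

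Let $E=E_\mu$ be an exceptional curve for which $b:=\xi d_\mu$ is an integer. Choose a rational function $u$ of order one along $E$, and set
$$
\varphi=(f/u^{rd_\mu})|_E\in K(E).
$$
Choose an algebraic function $w$ with $w^n=\varphi^{nc}$. Let $C_\mu$ be the smooth projective curve with function field $K(E)(w)$. After enlarging $K$, it is a geometrically connected cyclic cover of $E$. We associate to the vertex $\mu$ the space
$$
V_\mu(\xi):=H^0(C_\mu,\Omega^1)\cap w^{-1}\Omega^1_{K(E)},
$$
which is an eigenspace of the Galois group of the cover. For a $2$-form $\eta$ with $\ord_\mu\eta\ge b-1$, define
$$
\res(\eta):=w^{-1}\Res_E(u^{-b}\eta).
$$
This is a rational form on $C_\mu$, and it is nonzero exactly when $\ord_\mu\eta=b-1$. Replacing $u$ by $hu$ multiplies both $\Res_E(u^{-b}\eta)$ and $w$ by $h^{-b}|_E$. So $\res(\eta)$ does not depend on $u$.

\begin{lem}\label{lift}
If $\eta\in\cJ(\fa^{\xi-})$, then $\res(\eta)$ has at most simple poles. Every element of $V_\mu(\xi)$ is equal to $\res(\eta)$ for some $\eta\in\cJ(\fa^{\xi-})$.
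\end{lem}

\begin{proof}
Let $P$ be a geometric point of $E$, and take for $u$ a local equation of $E$ at $P$. The order $m_P$ of $\varphi$ at $P$ is the multiplicity of the other component of $F$ through $P$, or zero if there is none. Let $\rho$ be a rational form on $E$. At a point over $P$ with ramification index $e$, the form $\rho/w$ has order
$$
e(\ord_P\rho-cm_P+1)-1.
$$
It therefore has at most a simple pole if $\ord_P\rho\ge\lceil cm_P\rceil-1$, and it is regular if and only if $\ord_P\rho\ge\lfloor cm_P\rfloor$. The former condition holds for $\rho=\Res_E(u^{-b}\eta)$ when $\eta\in\cJ(\fa^{\xi-})$. This gives the first claim.

The latter condition identifies $V_\mu(\xi)$ with the global sections of the last term of the residue sequence
$$
0\to\omega_X(-\lfloor\xi D\rfloor)\to\omega_X(E-\lfloor\xi D\rfloor)\to\omega_E\otimes\cO_X(-\lfloor\xi D\rfloor)\to0.
$$
By \eqref{vanishing}, all of them lift to the middle term. The global sections of the middle term lie in $\cJ(\fa^{\xi-})$.
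\end{proof}

For almost all $\fp$, the resolution, the functions $f,u,w$ and the curve $C_\mu$ with its Galois action have good reduction, with the same numerical data. The reduction $V_\mu(\xi)_\fp$ is then the corresponding eigenspace on the reduced curve. If $\fp$ has degree one, then $w^{p-1}=\varphi^{(p-1)c}$, and so
\begin{equation}\label{twist}
\cC(\rho/w)=\cC(\varphi^{(p-1)c}\rho)/w.
\end{equation}
In particular, $\cC$ is an $\bbF_p$-linear endomorphism of $V_\mu(\xi)_\fp$.

\begin{lem}\label{iterate}
The following holds for almost all primes $\fp$ of degree one. Suppose that $\eta\in\omega_{R_\fp}$ satisfies $\ord_\mu\eta\ge b-1$ and $\cC^e(\res\eta)\ne0$ for all $e$. Then $\xi$ is an $F$-jumping number of $\fa_\fp$.
\end{lem}

\begin{proof}
Set $T\eta=\cC(f^{(p-1)c}\eta)$. Since $crd_\mu=b$, we have
$$
u^{-b}\,T\eta=\cC\big((f/u^{rd_\mu})^{(p-1)c}\,u^{-b}\eta\big).
$$
Hence $\ord_\mu T\eta\ge b-1$, and \eqref{rescar} and \eqref{twist} give $\res(T\eta)=\cC(\res\eta)$. It follows that $\ord_\mu T^e\eta=b-1$ for every $e$. By \eqref{tauJ}, we get $T^e\eta\notin\tau(\fa_\fp^\xi)$. On the other hand, $f\in\fa^r$, so that
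$$
T^e\eta=\cC^e(f^{(p^e-1)c}\eta)\in\cC^e\big(\fa_\fp^{(p^e-1)\xi}\omega_{R_\fp}\big)\subset\tau\big(\fa_\fp^{\xi(1-p^{-e})}\big).
$$
The exponents $\xi(1-p^{-e})$ increase to $\xi$, which proves the claim.
\end{proof}

\begin{prop}\label{reduction}
After a finite extension of $K$, the following hold.
\begin{itemize}
\item[i)] If $\xi$ is a jumping number, then either it is an $F$-jumping number of $\fa_\fp$ for almost all $\fp$ of degree one, or $V_\mu(\xi)\ne0$ for some vertex $\mu$ with $\xi d_\mu\in\bbZ$.
\item[ii)] If $V_\mu(\xi)\neq0$, then $\xi$ is a jumping number. It is an $F$-jumping number of $\fa_\fp$ for almost all those $\fp$ of degree one at which $\cC$ has nonzero trace on $V_\mu(\xi)_\fp$.
\end{itemize}
\end{prop}

\begin{proof}
i) Take $\eta$ and $\mu$ as in \eqref{witness}. Suppose first that $E_\mu$ is not exceptional. For almost all $\fp$, there is then a height one prime of $R_\fp$ at which $\fa_\fp$ has order $d_\mu$. In the corresponding discrete valuation ring, $\tau(\fa_\fp^t)$ has order $\lfloor td_\mu\rfloor$. So the test ideal jumps at $\xi$.

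Suppose next that $E_\mu$ is exceptional. By Lemma~\ref{lift}, the nonzero form $\res(\eta)$ has at most simple poles. If it has no pole, then $V_\mu(\xi)\ne0$. If it has a pole, then the residue there is nonzero modulo almost all $\fp$. No power of $\cC$ kills such a form, and Lemma~\ref{iterate} applies.

ii) Use Lemma~\ref{lift} to lift a basis of $V_\mu(\xi)$ to $\cJ(\fa^{\xi-})$. The lifts satisfy \eqref{witness}, so $\xi$ is a jumping number. For almost all $\fp$, their reductions give a basis of $V_\mu(\xi)_\fp$. If the trace of $\cC$ is nonzero, then $\cC$ is not nilpotent. Thus some element of this basis is not killed by any power of $\cC$, and Lemma~\ref{iterate} applies again.
\end{proof}

\section{A zero estimate}\label{zero}

Let $A$ be an abelian variety of dimension $g\geq 1$ over a number field $K\subset\bbC$. Let $v_1,\dots,v_g$ be a basis of $\Lie A$, and let $\lambda$ be the linear form with $\lambda(v_1)=1$ and $\lambda(v_j)=0$ for $j\ge2$. We assume that
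\begin{equation}\label{H}
\text{no nonzero abelian subvariety of $A_\bbC$ has its Lie algebra in $\ker\lambda$.}
\end{equation}

Fix a symmetric very ample line bundle $\cL$ on $A$. Choose a basis $\sigma_0,\dots,\sigma_l$ of its sections with $\sigma_0(0)\neq0$ and $\sigma_i(0)=0$ for $i\geq 1$, and put $x_i=\sigma_i/\sigma_0$. We order the basis so that $x_1,\dots,x_g$ are local coordinates at the origin. On $A\times\mathbb A^1$, with coordinate $z$ on the second factor, consider the commuting derivations
$$
\partial_1=v_1+\frac{\partial}{\partial z},\qquad \partial_j=v_j\quad(2\le j\le g).
$$
At every point they span the kernel of the form $dz-\lambda$. For $y\in\bbC^g$, write $e(y)=\exp(\sum y_jv_j)\in A(\bbC)$. For a function $P$ which is regular at the origin of $A\times\mathbb A^1$, we have
$$
\widetilde P(y):=P(e(y),y_1)=\sum_{\beta\in\mathbb N^g}\partial^\beta P(0)\,\frac{y^\beta}{\beta!}.
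$$
Given an integer $\kappa\ge1$, we define the \textit{weight} of $\beta$ to be
$$
\|\beta\|=\beta_1+\kappa(\beta_2+\dots+\beta_g).
$$

\begin{lem}\label{zeroestimate}
There is a constant $c_0$ with the following property. Let $Q\ge\kappa$ be an integer. Let $P$ be a nonzero function on $A\times\mathbb A^1$ given by a polynomial of degree at most $Q$ in the $x_i$ and of degree at most $Q$ in $z$. Then $\partial^\beta P(0)\ne0$ for some $\beta$ with
$$
\|\beta\|\le c_0\,\kappa^{1-1/g}\,Q^{1+1/g}.
$$
\end{lem}

\begin{proof}
Suppose that $N>0$ and that $\partial^\beta P(0)=0$ whenever $\|\beta\|<N$. We have to bound $N$.

The function $P$ comes from a section of $(\cL\boxtimes\cO(1))^Q$ on $A\times\mathbb P^1$. Its order of vanishing at any point is at most the degree of the divisor of this section, which is $c_1Q$ for a constant $c_1$. If $N\le2c_1\kappa Q$, then we are done, since $\kappa\le Q$. So assume that $N>2c_1\kappa Q$. Let $I$ be the ideal of the local ring at the origin generated by the $\partial^\beta P$ with $\|\beta\|\le N/2$. These include all $\partial^\beta P$ of total order at most $c_1Q$.

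We claim that $I$ has finite colength. Otherwise its generators vanish on an irreducible curve $Z$. Suppose that $dz-\lambda$ vanishes on $Z$. On the smooth projective model of $Z$, the form $dz=\lambda$ is then holomorphic. Hence $z$ is constant and $\lambda$ pulls back to zero. The image of the Jacobian of this curve in $A$ then contradicts \eqref{H}. So at a general point of $Z$, the tangent line of $Z$ and the $\partial_j$ span the whole tangent space. As all $\partial^\beta P$ of total order at most $c_1Q$ vanish along $Z$, the function $P$ vanishes at such a point to order greater than $c_1Q$. This is impossible, and the claim follows.

For $P'\in I$, the series $\widetilde{P'}$ has no terms of weight less than $N/2$. Moreover, every truncated power series in $y$ comes from some function, because $x_1,\dots,x_g$ are local coordinates. Therefore
\begin{equation}\label{lower}
\operatorname{colength}I\ge\#\{\beta\mid\|\beta\|<N/2\}\ge\frac{(N/2)^g}{g!\,\kappa^{g-1}}.
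\end{equation}

To bound the colength from above, write $P=\sum_{i\le Q}z^is_i/\sigma_0^Q$ with $s_i\in H^0(A,\cL^Q)$. As $\cL$ is symmetric, its pullbacks to $A\times A$ by the sum and by the difference have tensor product $\cL^2\boxtimes\cL^2$. Thus
$$
U(a,y)=\left(\frac{\sigma_0(a+e(y))\,\sigma_0(a-e(y))}{\sigma_0(a)^2\,\sigma_0(e(y))^2}\right)^Q
$$
is a holomorphic unit near $(a,y)=(0,0)$, and
$$
U(a,y)\,P(a+e(y),z+y_1)=\sum_{i\le Q}(z+y_1)^i\,\frac{s_i(a+e(y))\,\sigma_0(a-e(y))^Q}{\sigma_0(a)^{2Q}\,\sigma_0(e(y))^{2Q}}.
$$
The Taylor coefficients in $y$ of the right hand side are sections of $\cL^{2Q}\boxtimes\cO(Q)$, divided by $\sigma_0^{2Q}$. Those of weight at most $N/2$ generate $I$, since $U$ is a unit. Take $g+1$ general linear combinations of them. These have an isolated common zero at the origin. The bundle is globally generated, so by B\'ezout's theorem \cite[Section 12.2]{F} their intersection multiplicity there is at most its top self-intersection number. This gives
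$$
\operatorname{colength}I\le(g+1)\,2^g\,(\cL^g)\,Q^{g+1}.
$$
Comparing with \eqref{lower} yields the bound for $N$.
\end{proof}

\section{Traces of the Cartier operator}

\begin{thm}\label{power}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$ of degree $m$. Let $v\in\Lie A$, and let $\lambda$ be a linear form on $\Lie A$ with $\lambda(v)\ne0$. Let $\cP$ be the set of primes of good reduction at which $v$ and $\lambda$ are integral and $\lambda(v^{[p]})\not\equiv0\pmod\fp$. Then
$$
\liminf_{Y\to\infty}\frac1{\log Y}\sum_{\fp\in\cP,\ p\le Y}\frac{\log\Nm\fp}{p}\ \ge\ \frac{m}{2g+2}.
$$
\end{thm}

\begin{proof}
The largest abelian subvariety whose Lie algebra lies in $\ker\lambda$ is defined over $K$. Dividing by it does not increase $g$, and it changes $\cP$ by only finitely many primes. We may therefore assume \eqref{H}. Rescaling $v$ or $\lambda$ also changes $\cP$ by a finite set.

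We use the notation of Section~\ref{zero}, with $v_1=v$ and with $v_2,\dots,v_g$ a basis of $\ker\lambda$. After multiplying the $v_j$ by a positive integer and rescaling $\lambda$, we may assume that the $\partial_j$ preserve the ring $\cO_K[x_1,\dots,x_l,z]$. Its elements take values in $\cO_K$ at the origin.

Fix $0<\epsilon<1/2$, and let $Q$ be a large integer. The implied constants below may depend on $\epsilon$, but not on $Q$.

\smallskip
\textit{The auxiliary function.}
Choose $\theta>0$ with $m\,g!\,\theta^g\le\epsilon/2$, and put $N=\lfloor\theta Q^{1+1/g}\rfloor$. Consider the monomials in $x_1,\dots,x_g,z$ of degree at most $Q$ in the $x_i$ and at most $Q$ in $z$. They are linearly independent, and there are at least $Q^{g+1}/g!$ of them. We look for a $\bbZ$-linear combination $P$ of them such that
\begin{equation}\label{siegel}
\partial^\beta P(0)=0\qquad\text{whenever }\beta_1+\dots+\beta_g<N.
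\end{equation}
In terms of an integral basis of $K$, this is a system of at most $mN^g$ linear equations over $\bbZ$. By Cauchy's inequality on a fixed small polydisc, applied at each embedding of $K$, its coefficients are at most $\exp(N\log N+O(N))$ in absolute value. The number of equations is at most $\epsilon/2$ times the number of unknowns. Siegel's lemma gives a solution $P\neq 0$ whose coefficients are bounded by some $B$ with
$$
\log B\le\epsilon N\log N+O(N).
$$

\smallskip
\textit{The first nonzero derivative.}
Fix an integer $\kappa$, independent of $Q$, with $c_0\kappa^{-1/g}\le\epsilon\theta/2$. Choose $\beta$ of least weight such that
$$
\alpha:=\partial^\beta P(0)\in\cO_K
$$
is nonzero. Put $s=\beta_1$ and $t=\beta_2+\dots+\beta_g$. Lemma~\ref{zeroestimate} gives
$$
s=O(Q^{1+1/g})\quad\text{and}\quad t\le c_0\kappa^{-1/g}Q^{1+1/g}\le\epsilon N.
$$
By \eqref{siegel}, we have $s\ge N-t\ge N/2$. Consequently,
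\begin{equation}\label{st}
s\asymp Q^{1+1/g},\qquad t\le2\epsilon s,\qquad \log B\le2\epsilon s\log s+O(s).
\end{equation}

\smallskip
\textit{Divisibility.}
We leave out a fixed finite set of primes, including those with $p\le\kappa$. At the remaining primes, $A$ has good reduction, the $x_i$ are regular along the zero section, and the $v_j$ reduce to a basis of the Lie algebra.

Let $\fp\notin\cP$ be such a prime. Then $v_1^{[p]}\equiv\sum_{j\ge2}\gamma_jv_j\pmod\fp$ for some $\gamma_j\in\cO_K$. Also $(\partial/\partial z)^p\equiv0\pmod \fp$. So the operator
$$
\Delta=\partial_1^p-\sum_{j\ge2}\gamma_j\partial_j
$$
maps the local ring of the integral model of $A\times\mathbb A^1$, at the origin of the special fibre, into $\fp$ times itself. Let $h=\lfloor s/p\rfloor$. We claim that
$$
\alpha=\big(\Delta^h\,\partial_1^{\,s-hp}\,\partial_2^{\beta_2}\cdots\partial_g^{\beta_g}P\big)(0).
$$
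Indeed, expand $\Delta^h$. Every term other than $\partial_1^{hp}$ replaces some factors $\partial_1^p$, of weight $p$, by factors $\partial_j$, of weight $\kappa<p$. These terms contribute zero by the minimality of $\|\beta\|$. It follows that $\alpha\in\fp^h$. Using $\sum_{p\le s}\log p=O(s)$, we obtain
\begin{equation}\label{divisible}
\log|\Nm_{K/\bbQ}\,\alpha|\ge s\sum_{\fp\notin\cP,\ p\le s}\frac{\log\Nm\fp}{p}-O(s).
\end{equation}

\smallskip
\textit{Size.}
Fix any embedding of $K$ in $\bbC$. Then $x_i(e(y))=\vartheta_i(y)/\vartheta_0(y)$ for entire theta functions $\vartheta_i$ with $\vartheta_0(0)=1$ and $\log|\vartheta_i(y)|\le O(1+|y|^2)$. The function $\Phi=\vartheta_0^Q\widetilde P$ is entire. By the minimality of $\|\beta\|$, its coefficient of $y^\beta$ is $\alpha/\beta!$.

Put $\varrho=(s/Q)^{1/2}$. On the torus $|y_1|=\varrho$, $|y_2|=\dots=|y_g|=1$, we have
$$
\log|\Phi|\le\log B+O(Q\varrho^2)=\log B+O(s).
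$$
By \eqref{st}, we also have $\log\varrho=(\log s)/(2g+2)+O(1)$. Since $\beta!\le s!\,t!$, Cauchy's inequality and \eqref{st} give
\begin{equation}\label{size}
\log|\alpha|\le\Big(1-\frac1{2g+2}+4\epsilon\Big)s\log s+O(s).
\end{equation}

\smallskip
\textit{Conclusion.}
By Mertens' theorem, the sum of $(\log\Nm\fp)/p$ over all $\fp$ with $p\le s$ is $m\log s+O(1)$. Summing \eqref{size} over the $m$ embeddings and comparing with \eqref{divisible}, we find
$$
\sum_{\fp\in\cP,\ p\le s}\frac{\log\Nm\fp}{p}\ge m\Big(\frac1{2g+2}-4\epsilon\Big)\log s-O(1).
$$
Given a large $Y$, take $Q=\lfloor Y^{g/(g+1)}\rfloor$. Then $s\asymp Y$, so replacing $s$ by $Y$ changes both sides by $O(1)$. Now let $\epsilon\to0$.
\end{proof}

The sum in Theorem~\ref{power} involves primes of all degrees, whereas we need primes of degree one. The next proof removes the others by passing to a power of the abelian variety.

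\begin{cor}\label{trace}
Let $C$ be a smooth projective curve of genus $g$ over a number field $K$. Let $V\subset H^0(C,\Omega^1)$ be a subspace of dimension $q\ge1$ whose reduction $V_\fp$ is stable under $\cC$ for almost all $\fp$ of degree one. Then the primes of degree one at which $\cC$ has nonzero trace on $V_\fp$ have lower logarithmic density at least $1/(2qg+2)$.
\end{cor}

\begin{proof}
Let $J$ be the Jacobian of $C$. Take a basis $\omega_1,\dots,\omega_q$ of $V$ and vectors $w_1,\dots,w_q\in\Lie J$ with $\omega_i(w_j)=\delta_{ij}$. By \eqref{dual}, at almost all primes of degree one the trace in question is $\sum_i\omega_i(w_i^{[p]})$.

Let $a_1,\dots,a_m$ be a basis of $K$ over $\bbQ$, and let $b_1,\dots,b_m$ be its dual basis for the trace form. Then
$$
\sum_j\iota(a_j)\,\iota'(b_j)=\delta_{\iota,\iota'}
$$
for any two embeddings $\iota,\iota'$ of $K$ in $\bbC$. For almost all $p$, the same identity holds for any two homomorphisms $\cO_K\to\overline{\bbF}_p$. Apply it to reduction modulo $\fp$ and to its composition with Frobenius. We see that $\sum_ja_j^pb_j$ is $1$ modulo $\fp$ if $\fp$ has degree one, and is $0$ otherwise.

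On $A=J^{qm}$, consider the vector $v=(a_jw_i)_{i,j}$ and the linear form $\lambda\big((u_{ij})\big)=\sum_{i,j}b_j\omega_i(u_{ij})$. Then $\lambda(v)=q\ne0$, and
$$
\lambda(v^{[p]})\equiv\Big(\sum_ja_j^pb_j\Big)\sum_i\omega_i(w_i^{[p]})\pmod\fp.
$$
Up to finitely many primes, the set $\cP$ of Theorem~\ref{power} is therefore the set in the statement. Its lower logarithmic density is at least $m/(2qmg+2)\ge1/(2qg+2)$.
\end{proof}

\section{Main result}

\begin{thm}\label{main}
Let $k$ be a field of characteristic zero, let $\fa$ be a nonzero proper ideal of $k[x,y]_{(x,y)}$, and let $\xi>0$.
\begin{itemize}
\item[i)] For any model of $\fa$ over $S$, the number $\xi$ is a jumping number of $\fa$ if and only if it is an $F$-jumping number of $\fa_s$ for a Zariski dense set of closed points $s\in\Spec S$.
\item[ii)] If $k$ is a number field and $\xi$ is a jumping number of $\fa$, then the primes $\fp$ for which $\xi$ is an $F$-jumping number of $\fa_\fp$ have positive lower logarithmic density.
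\end{itemize}
\end{thm}

\begin{rem}
An ideal of finite colength in any two-dimensional regular local ring with residue field $k$ of characteristic zero is, after completion, extended from $k[x,y]$. So the theorem applies to the complete ideals of \cite{HJ} in characteristic zero. For these, the right hand side of the formula in the introduction is the union of the sets $\mathcal H^\fa_\mu$ computed there.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{main}]
We begin with ii). Take a finite extension $K$ of $k$ as in Proposition~\ref{reduction}. Either $\xi$ is an $F$-jumping number at almost all primes of $K$ of degree one, or some $V_\mu(\xi)$ is nonzero. In the latter case Corollary~\ref{trace} applies to $V_\mu(\xi)$ by \eqref{twist}, and we use Proposition~\ref{reduction}\,ii). In both cases, $\xi$ is an $F$-jumping number at a set of degree one primes of $K$ of positive lower logarithmic density. The primes of $k$ below them have the same residue fields, and each has at most $[K:k]$ primes above it. This proves ii).

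For i), suppose first that $\xi$ is not a jumping number. Choose rational numbers $t_1<\xi<t_2$ with $\cJ(\fa^{t_1})=\cJ(\fa^{t_2})$. By the theorem of Hara and Yoshida, $\tau(\fa_s^{t_1})=\tau(\fa_s^{t_2})$ for all $s$ in a dense open set. So $\xi$ is not an $F$-jumping number there.

Suppose then that $\xi$ is a jumping number. We may extend $k$ and enlarge $S$. Indeed, the resulting map of spectra is dominant and preserves closed points, and test ideals commute with extensions of finite fields. So we may assume that the log resolution and a form $\eta$ as in \eqref{witness} are defined over $S$. Over a dense open set, the fibres are log resolutions with the same numbers $d_\mu$ and $\ord_\mu\eta$.

Let $U$ be any nonempty open subset of this set. Choose a homomorphism from $S$ to a number field whose kernel lies in $U$. By \eqref{witness}, the number $\xi$ is a jumping number of the specialized ideal. By ii), it is an $F$-jumping number at infinitely many primes. Almost all of these primes define closed points of $U$. This proves the density.
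\end{proof}

The primes given by Theorem~\ref{main} depend on $\xi$. For plane curves, a different argument treats many jumping numbers at the same time.

\begin{thm}\label{half}
Let $\fa=(f)$ be a nonzero proper principal ideal of $k[x,y]_{(x,y)}$, where $k$ is a number field. There is a finite extension $K$ of $k$ such that, for almost all primes $\fp$ of $K$ of degree one, at least half of the jumping numbers of $\fa$ in $(0,1]$ are $F$-jumping numbers of $\fa_\fp$.
\end{thm}

\begin{proof}
The number $1$ is always an $F$-jumping number of $\fa_\fp$. For $\xi<1$ we take $r=1$ in Section~\ref{residues}. Only finitely many denominators $n$ occur among the jumping numbers, and it is enough to prove the claim for each of them separately.

By Proposition~\ref{reduction}\,i), we may assume that $V_\mu(\xi)\ne0$ for some $\xi$ with denominator $n$. Let $w_1^n=\varphi$. For every $a$ prime to $n$ with $0<a<n$, we can take $w=w_1^a$ in the definition of $V_\mu(a/n)$. So these spaces are eigenspaces on a single curve $C$. Let $G$ be the Galois group of the cover, which is cyclic of order $n_0\mid n$. As $a$ varies, each faithful character of $G$ occurs equally often. By Proposition~\ref{reduction}\,ii), it suffices to show that $\cC$ has nonzero trace on at least half of the corresponding eigenspaces.

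The eigenspaces of the faithful characters in the first $\ell$-adic cohomology of $C$ have a common dimension $q\ge1$. Take a prime $\ell\nmid qn$, and enlarge $K$ so that the $\ell$-torsion of the Jacobian is rational. Let $\fp$ have degree one, and let $t_\chi$ be the trace of the Frobenius $\mathrm{Fr}$ on the eigenspace of a faithful character $\chi$. The traces of the maps $\gamma\,\mathrm{Fr}$, for $\gamma\in G$, are integers. Hence the $t_\chi$ are the conjugates of one algebraic integer $t$ of the field $\bbQ(\zeta_{n_0})$. They satisfy $|t_\chi|\le q\sqrt p$ by Weil's theorem. They are nonzero, because $t_\chi\equiv q$ modulo a prime over $\ell$.

Apply the fixed point formula modulo $p$ of \cite{F2} to the twist of $C_\fp$ by $\gamma$. It shows that the trace of $\gamma\,\mathrm{Fr}$ on $\ell$-adic cohomology is congruent to its trace on $H^1(C_\fp,\cO)$. Averaging over $G$ and using Serre duality, we see that the residues of the $t_\chi$ modulo $\fp$ are the traces of $\cC$ on the eigenspaces in question.

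Let $\nu$ of these residues be zero, and write $\phi=[\bbQ(\zeta_{n_0}):\bbQ]$. Since $p$ splits completely in this field, $t$ lies in $\nu$ distinct primes above $p$. Taking norms gives
$$
p^\nu\le(q\sqrt p\,)^{\phi}.
$$
Thus $\nu\le\phi/2$ for large $p$.
\end{proof}

\section{Examples}

\subsubsection*{Unions of lines}

\begin{exmp}
Let $f$ be a product of $d\ge3$ distinct linear forms over a number field, none of them a multiple of $y$. One blowup gives a log resolution. With $u=y$ and $t=x/y$, we have $\varphi(t)=f(t,1)$. The jumping numbers in $(0,1)$ are the numbers $a/d$ with $2\le a\le d-1$. The space $V_\mu(a/d)$ has the basis $t^{j-1}dt/w$, where $1\le j\le a-1$. If $p\equiv1\pmod d$ and
$$
\varphi(t)^{a(p-1)/d}=\sum_ic_it^i,
$$
then by \eqref{twist} the matrix of $\cC$ is $(c_{ip-j})_{1\le i,j\le a-1}$. For $a=2$ it has a single entry. For larger $a$, knowing that the matrix is nonzero would not be enough, because it could be nilpotent. Corollary~\ref{trace} shows that
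$$
c_{p-1}+c_{2(p-1)}+\dots+c_{(a-1)(p-1)}\not\equiv0\pmod\fp
$$
for a positive proportion of primes, wherever the lines are placed. At almost all of these primes, $a/d$ is an $F$-jumping number.
\end{exmp}

\begin{exmp}
Take $d=2g+2$ and $\xi=1/2$ in the previous example. Then $V_\mu(\xi)$ is the space of all holomorphic forms on the hyperelliptic curve $w^2=\varphi(t)$. The map $\res$ identifies it with the homogeneous $2$-forms of degree $g+1$, where $dx\wedge dy$ has degree two. By \cite[Lemma 2.1]{BMS2},
$$
\tau\big(f^{(p-1)/(2p)}\big)=\cC\big(f^{(p-1)/2}\omega_R\big).
$$
The part of degree $g+1$ of this ideal corresponds to $\cC(V_\mu(\xi)_\fp)$. On the other hand, $\cJ(f^{(p-1)/(2p)})$ contains all forms of that degree. Equality of the two ideals therefore forces the curve to be ordinary. This is the obstacle to strengthening Theorem~\ref{main} to the full conjecture of~\cite{MS}: one would need a nonzero determinant, where we obtain a nonzero trace.
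\end{exmp}

\subsubsection*{The density bound}

\begin{exmp}
The constant in Theorem~\ref{power} is close to optimal. Let $A_0$ be an elliptic curve over $\bbQ$ with complex multiplication, and let $a_p$ be its traces of Frobenius. Let $M$ be a compositum of quadratic fields, of degree $g$, which does not contain the field of complex multiplication. Let $A$ be the product of the twists of $A_0$ by the $g$ characters $\chi$ of $\operatorname{Gal}(M/\bbQ)$. Choose $v$ and $\lambda$ so that they pair to $1$ on each factor. Then
$$
\lambda(v^{[p]})\equiv a_p\sum_\chi\chi(p)\pmod p.
$$
For large $p$, this is nonzero exactly when $p$ splits completely both in $M$ and in the field of complex multiplication. These primes have density $1/(2g)$, while Theorem~\ref{power} gives the lower bound $1/(2g+2)$.
\end{exmp}

\end{document}
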